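\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}

\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{note}[thm]{Note}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Polarized log terminal varieties]{Quasi-projectivity of moduli of
\\ polarized log terminal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

A {\it polarized klt variety} is a pair $(X,L)$, where $X$ is a positive
dimensional projective variety over $\C$ with Kawamata log terminal
singularities and $L$ is an ample line bundle. Such pairs have separated
moduli spaces if $X$ is not uniruled, and also if $K_X$ is nef;
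see (\ref{moduli}). For singular varieties, neither assumption implies
the other. The moduli spaces are constructed as algebraic spaces, and we
always take them to be of finite type.

We decide whether these spaces are quasi-projective. The answer is
different in the two cases.

\begin{thm}\label{thm1}
There is a separated moduli space $M$ of polarized, non-uniruled klt
varieties, described in (\ref{exmp}), which is not quasi-projective.
In fact, there are two distinct closed points of $M$ that have the same
image under every morphism from $M_{\rm red}$ to a projective space.
\end{thm}

\begin{thm}\label{thm2}
Every moduli space of polarized klt varieties with nef canonical class
is a quasi-projective scheme.
\end{thm}

Separatedness for smooth, non-ruled varieties is due to Matsusaka and
Mumford \cite{MM}. Quasi-projectivity of separated moduli spaces of
polarized manifolds was asserted in \cite{ST} and disproved in
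\cite{Kol06}. The varieties in those counterexamples are ruled.
By (\ref{thm1}), excluding uniruled varieties is not a remedy once klt
singularities are allowed. Our example needs singularities that are not
canonical, and it says nothing about smooth, non-uniruled varieties;
see (\ref{note}).

Viehweg proved quasi-projectivity for manifolds with semiample canonical
class, and he also treated canonical singularities
\cite[1.13 and Chap.~8]{Vie}. For klt varieties with semiample canonical
class, Jiang \cite{Jia} recently proved that the {\it normalization} of the
moduli space is quasi-projective, and that so is the space itself if its
non-normal locus is proper. A related result in Kodaira dimension 1,
for the seminormalization, is due to Hattori \cite{Hat}. These restrictions
cannot be removed formally, since ampleness does not descend from the
normalization of a non-proper scheme \cite[Prop.~2]{Kol11}.
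In (\ref{thm2}) the moduli space may be non-normal and non-reduced.

For (\ref{thm2}) we view the members $D$ of a linear system $|L^m|$ as
stable pairs $(X,cD)$, as is done for Calabi--Yau varieties in \cite{KX}.
The whole linear system then gives a complete subvariety of the moduli space
of stable pairs. Its Chow form provides coordinates for $(X,L)$.

For (\ref{thm1}) we use varieties fibered over the ruled surfaces
${\mathbb F}_1$ and ${\mathbb F}_3$. Each kind is parametrized by an open
subset of a vector space, and a map from $M$ to a projective space is given
on each by semi-invariant polynomials. The degeneration of ${\mathbb F}_1$
to ${\mathbb F}_3$ forces the two sets of polynomials to have the same weight
for a certain $\Gm$-action. Testing them on very singular members shows
that the weights are different.

\begin{say}[Families and stable pairs]\label{pairs}
A {\it family} of polarized klt varieties is a flat, proper morphism
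$X\to S$ with klt fibers, together with a section $L$ of the relative Picard
functor which is ample on the fibers. We require that the reflexive powers
$\omega_{X/S}^{[m]}$ be flat and commute with base change.
These families form an algebraic stack, locally of finite type over $\C$;
see \cite{Kol23} for the foundations.

We use the following theorem; see \cite[Thm.~8.2]{Kol23} and \cite{KP}.
Fix a rational number $0<c<1$. The stable pairs $(X,cD)$ of given dimension
and volume have a separated moduli stack, whose coarse moduli space
${\rm SP}$ is projective.
We apply this only to a family $X\to S$ as above with a relative, effective
Cartier divisor $D$ such that every $(X_s,cD_s)$ is klt and
$K_{X_s}+cD_s$ is ample. This is a stable family, whether or not $S$ is
reduced.

Let $(X,L)\to S$ be a family over a base of finite type such that every
$K_{X_s}$ is nef. Choose $m$ such that every $L_s^m$ is very ample and has no
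higher cohomology. The divisors $D\in |L_s^m|$, for all $s$, are parametrized
by a Noetherian space. The loci where $(X_s,\frac1j D)$ is klt, for
$j=2,3,\dots$, form an increasing open cover of it. Thus there is a
rational $c>0$ such that
$$
(X_s,cD) \qtq{is klt and stable for every $s$ and every} D\in |L_s^m|.
\eqno{(\ref{pairs}.1)}
$$
\end{say}

\begin{say}[The moduli spaces]\label{moduli}
We recall why the two assumptions give separated moduli spaces.

\medskip
{\it Claim.} Let $(X,L)$ and $(X',L')$ be families over a scheme $S$ of finite
type. Assume that all fibers have nef canonical class, or that no fiber is
uniruled. Then the scheme of isomorphisms between the two families is finite
over $S$.
\medskip

Embedding the fibers by a power of the polarization shows that this scheme
is affine over $S$. It remains to check properness. So assume that $S$ is a
smooth curve and that an isomorphism is given over $S\setminus\{0\}$.
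Working \'etale locally at $0$, we may assume that $L,L'$ are line bundles
which agree over $S\setminus\{0\}$.

In the nef case, choose $m,c$ such that (\ref{pairs}.1) holds for both
families. Take $D\in |L^m|$ not containing $X_0$. The closure $D'$ in $X'$
of $D\setminus X_0$ is a member of $|L'^m|$ not containing $X'_0$.
Both $(X,cD)$ and $(X',cD')$ are stable near $0$, so the isomorphism extends.

In the other case we follow \cite{MM}. By inversion of adjunction $X$ is klt.
Every exceptional divisor over a klt variety is contracted by a suitable
minimal model program run on a log resolution \cite{BCHM}, hence it is
uniruled \cite{Kaw}. So $X'_0$ is not exceptional over $X$, and
$X\dasharrow X'$ is an isomorphism in codimension 1. It identifies the
section rings of $L$ and $L'$ near $0$, thus it is an isomorphism. This
proves the Claim.

Let $\cM$ be a locally closed substack of finite type of the stack in
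(\ref{pairs}). If all of its members have nef canonical class, or none is
uniruled, then by the Claim and \cite{KM} it has a separated coarse moduli
space of finite type. These are the moduli spaces in (\ref{thm1}) and
(\ref{thm2}).

The non-uniruled varieties form an open substack. Indeed, the uniruled locus
of a family is closed under specialization \cite[IV.1.8]{Kol96}. It is also
constructible, by generic simultaneous resolution and the deformation
invariance of uniruledness in smooth families \cite[IV.1.10]{Kol96}.
\end{say}

\begin{exmp}\label{exmp}
Let $H:=\Gm^3$ act on 11 variables with the following degrees:
$$
\deg x_i=(1,0,0),\qquad \deg y_j=(j,3,0),\qquad
\deg u_j=\deg v_j=(0,j,1),
$$
where $i=0,1$ and $j=0,1,2$. For $t\in\C$ set
$$
Y_t:=(x_0^2y_0-x_1y_1=ty_2)\subset
Y:=(\A^2_x\setminus 0)\times(\A^3_y\setminus 0)\times(\A^6_{u,v}\setminus 0).
$$
This is a smooth family. Both $Y_1$ and $Y_0$ are isomorphic to
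$(\A^2\setminus 0)\times(\A^2\setminus 0)\times(\A^6\setminus 0)$, with
coordinates
$$
(x_0,x_1;\ y_0,y_1;\ u_j,v_j) \mbox{ on } Y_1 \qtq{and}
(x_0,x_1;\ w,y_2;\ u_j,v_j) \mbox{ on } Y_0.
\eqno{(\ref{exmp}.1)}
$$
Here $y_0=x_1w$ and $y_1=x_0^2w$ on $Y_0$, so $\deg w=(-1,3,0)$.
The first 4 coordinates are homogeneous coordinates on ${\mathbb F}_1$,
respectively on ${\mathbb F}_3$. In both cases the product $\Pi$ of the
10 coordinates has degree $(3,12,6)$. Set
$$
\delta:=(3,13,6).
$$

Let $n\geq 4$; its value is fixed in (\ref{pf1}). Take $\p^{n-1}$ with
coordinates $z_0,\dots,z_{n-1}$, and let $H$ act on it such that
$\zeta_i:=z_i/z_0$ has degree $\delta$ for $i\geq 1$.
For a regular function $f$ of degree $n\delta$ on $Y_t$ set
$$
\tilde X(t,f):=\bigl(z_1^n+\cdots+z_{n-1}^n=fz_0^n\bigr)
\subset Y_t\times \p^{n-1}
\qtq{and}
X(t,f):=\tilde X(t,f)/H.
$$
The quotient is taken inside the simplicial toric variety
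$(Y\times\p^{n-1})/H$. The latter is projective, since the degrees of the
groups of variables $x$, $y$, $(u,v)$, $z$ are triangular. Let $L$ be a sufficiently
ample line bundle on it. It is obtained from a power of $\cO_{\p^{n-1}}(1)$
and a character of $H$, and we use it to polarize every $X(t,f)$.

The hypersurface $\tilde X(t,f)$ is connected and flat over $Y_t$.
Its singular locus is
$$
(z_1=\cdots=z_{n-1}=f=df=0),
\eqno{(\ref{exmp}.2)}
$$
so it is normal. The stabilizer of a point of $Y_t$ is trivial unless two of
the three pairs $(u_j,v_j)$ vanish. In that case it is a group $\mu_3$, on
which the character $(0,1,0)$ is faithful. Thus $H$ acts freely outside
codimension 4. As $t$ and $f$ vary, the $X(t,f)$ are \'etale locally the
quotients of a flat family of normal, Gorenstein varieties by a finite group
that acts freely in codimension 1 on each fiber. Hence the reflexive powers
of the relative canonical sheaf are flat and commute with base change.
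The klt members are parametrized by an open set, over which we get a family
as in (\ref{pairs}).

Replacing $L$ by a power, we may assume that on each $X(t,f)$ it is very ample
and has no higher cohomology. The Hilbert polynomial does not depend on
$t$ and $f$. We let $M$ be the moduli space of all non-uniruled klt varieties
polarized by a very ample line bundle that has this Hilbert polynomial and no
higher cohomology.

The isomorphism class of $(X(t,f),L)$ does not change if $f$ is multiplied by
a nonzero constant. Nor does it change if $f$ is transported by an
$H$-equivariant isomorphism $Y_t\cong Y_{t'}$.
\end{exmp}

Next we show that $X(t,f)$ is klt and non-uniruled for many $f$, including
some that are divisible by a very high power of a coordinate.

\begin{say}[Canonical forms on $X(t,f)$]\label{forms}
Fix $t\in\{0,1\}$ and $f\neq 0$, and write $X:=X(t,f)$. For $a\in\R^{10}$,
let $\x^a$ be the formal monomial in the coordinates (\ref{exmp}.1) and
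let $a(\xi)$ be the exponent of the coordinate $\xi$. We often specify $a$ by
writing down $\x^a$. Set
$$
A_t:=\{a\in\R^{10}: \deg \x^a=(0,1,0)\}.
$$
This is a 7-dimensional affine space, and its integral points form a lattice
of full rank.

The residue form
$\rho:=\zeta_1^{1-n}d\zeta_2\wedge\cdots\wedge d\zeta_{n-1}$
generates the relative canonical sheaf of $\tilde X(t,f)\to Y_t$.
Multiplying it by the differentials of the 10 coordinates, we get a generator
of the canonical sheaf of $\tilde X(t,f)$ of degree
$(3,12,6)-\delta=-(0,1,0)$. Since $H$ acts freely in codimension 1,
the local sections of $\omega_X^{[m]}$ are identified with the functions of
degree $(0,m,0)$ on $\tilde X(t,f)$.

In particular, an integral point $a\in A_t$ gives a rational canonical form
on $X$, namely
$$
\omega_a=\Pi\,\x^a\cdot\eta\wedge\rho,
$$
where $\eta$ is an invariant volume form on the torus $T:=\Gm^{10}/H$.
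The measure $|\omega_a|^2$ makes sense for every $a\in A_t$.
Rescaling the $\zeta_i$ shows that the integral of $|\rho|^2$ over
$(\sum\zeta_i^n=b)$ is $C_n|b|^{-2/n}$. Here $C_n$ is finite, since $\rho$ is
holomorphic on the projective Fermat hypersurface. Therefore
$$
\int_X|\omega_a|^2=C_n\int_T|\Pi\,\x^a|^2\,|f|^{-2/n}\,|\eta|^2.
\eqno{(\ref{forms}.1)}
$$
We say that $a$ is {\it integrable for $f$} if this is finite.

Let $E$ be a prime divisor on a resolution of $X$. The function
$a\mapsto 1+{\rm ord}_E\,\omega_a$ extends to an affine function $\ell_E$
on $A_t$. It has two properties:
$$
\mbox{$\ell_E(a)$ is an integer if $a$ is integral, and $\ell_E(a)>0$ if $a$
is integrable.}
\eqno{(\ref{forms}.2)}
$$

A {\it chart} is a set $I$ of 3 coordinates, one from each group in
(\ref{exmp}.1). Let $X_I\subset X$ be the open set where these do not vanish.
The $X_I$ cover $X$. There is a unique $a_I\in A_t$ supported on $I$.
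The vector $3a_I$ is integral, and $\x^{3a_I}$ generates $\omega_X^{[3]}$
on $X_I$. Thus $X_I$ is klt iff $|\omega_{a_I}|^2$ is locally integrable
on $X_I$. If $a\in A_t$ and $a(\xi)\leq 0$ for every $\xi\notin I$, then
$|\x^{a_I-a}|$ is locally bounded on $X_I$. Hence
$$
\mbox{$X_I$ is klt if some integrable $a$ satisfies $a(\xi)\leq 0$ for every
$\xi\notin I$.}
\eqno{(\ref{forms}.3)}
$$
\end{say}

\begin{say}[Integrability in pencils]\label{pencil}
Let $Q\subset A_t$ be a 7-dimensional polytope with rational vertices, on which
all exponents are $\geq -1$. Choose an integer $e\geq 1$ such that $eq$ is
integral for every vertex $q$. Then the $(\Pi\,\x^q)^e$ are monomials of degree
$e\delta$. Let $V_Q$ be the vector space they span.

\medskip
{\it Claim.} Let $S$ be a finite set of interior points of $Q$. For every
$k\gg 1$ and $n=ek$, there is a 2-dimensional linear subspace
$P\subset V_Q^{k}$ with the following property. For every nonzero
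$(f_1,\dots,f_k)\in P$, the product $f:=f_1\cdots f_k$ is nonzero and all points
of $S$ are integrable for $f$.
\medskip

Let $Z\supset T$ be a smooth, projective toric variety whose fan refines the
normal fan of $Q$. Then $V_Q$ gives a base point free linear system on $Z$.
Let $\mu$ be an upper bound for the multiplicities of its members at all
points. Set $\psi:=\max_q|\Pi\,\x^q|$, and write the integrand of
(\ref{forms}.1) as
$$
\frac{|\Pi\,\x^a|^2\,|\eta|^2}{\psi^2}\cdot
\Bigl(\prod_{j=1}^k\frac{|f_j|}{\psi^e}\Bigr)^{-2/n}.
$$
In toric coordinates $\tau_i$ on $Z$, the density of the first factor is locally
comparable to $\prod|\tau_i|^{2b_i-2}$. Here $b_i$ is the difference between the
value at $a$ and the minimum on $Q$ of the affine function given by the divisor
$(\tau_i=0)$. So $b_i>0$ for $a\in S$, and these densities are locally in
$L^{\gamma}$ for some $\gamma>1$ which does not depend on $k$.

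Let $P$ be spanned by two general vectors $(g_1,\dots,g_k)$ and
$(g'_1,\dots,g'_k)$. For each $j$ the elements $g_j,g'_j$ are linearly
independent, so $f\neq 0$. The divisors $(sg_j+s'g'_j=0)$ are general members
of a base point free linear system on the 8-fold $Z\times\p^1_{s:s'}$.
Thus no 9 of them have a common point.

Therefore, for {\it every} nonzero element of $P$, the second factor above is
locally comparable to $|g|^{-2/n}$, where $g$ is a holomorphic function of
multiplicity at most $8\mu$. For such a function, $|g|^{-2\beta}$ is locally
integrable if $\beta<1/(8\mu)$ \cite[8.10]{Kol97}. By H\"older's inequality,
the Claim holds as soon as $ek>8\mu\gamma/(\gamma-1)$.
\end{say}

\begin{say}[Seven polytopes]\label{poly}
Set $\epsilon:=1/27$. For each of the 6 coordinates
$\xi\in\{x_0,x_1,u_0,v_0,u_1,v_1\}$, let $R_\xi\subset A_1$ be the open
polytope where
$$
\mbox{all exponents are $>-1$} \qtq{and} a(\xi)>-\epsilon.
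$$
Let $R_0\subset A_0$ be the open polytope where
$$
\mbox{all exponents are $>-1$},\qquad a(y_2)>-\epsilon \qtq{and}
2a(w)<2a(x_1)+a(x_0)+1.
$$

\medskip
{\it Claim.} Let $R\subset A_t$ be any of these 7 polytopes. There is a finite
set $S\subset R$ such that, if all points of $S$ are integrable for $f$, then
$X(t,f)$ is klt and not uniruled.
\medskip

First we put into $S$ a point as in (\ref{forms}.3) for each chart.
For $R_\xi$ we use $y_0^{1/3}$ if the chart contains $y_0$. If the chart
contains $y_1$, we use $(y_1/x_i)^{1/3}$, where $x_i\neq\xi$.
For $R_0$ we use $(x_iw)^{1/3}$ if the chart contains $x_i$ and $w$, and
$(y_2/x_0^2)^{1/3}$ if it contains $y_2$. Each of these points satisfies the
inequalities defining $R$. This ensures that $X(t,f)$ is klt.

To exclude uniruledness we find a regular 3-canonical form on a resolution.
The rounding argument below is akin to the use of the Fine interior
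for toric hypersurfaces \cite[Appendix to \S4]{Rei}.
Consider the integral points $a^1,a^2,a^3\in A_t$ given by
$$
u_1/u_0,\qquad u_2/u_1,\qquad y_0u_0/u_2,
$$
where $y_0$ means $x_1w$ if $t=0$. If $R$ is $R_{u_0}$ or $R_{u_1}$, we use the
$v_j$ instead of the $u_j$. The barycenter $p$ of the $a^i$ is $y_0^{1/3}$,
and it lies in $R$. Each $a^i$ has exactly one exponent equal to $-1$, and it
satisfies all the other inequalities of $R$ strictly.

Let $\ell$ be an affine function on $A_t$ that takes integer values at the
integral points. We claim that
$$
\ell>0 \mbox{ on } R \qtq{implies} \ell(p)\geq 1.
\eqno{(\ref{poly}.1)}
$$
The $\ell(a^i)$ are nonnegative integers. If none of them is 0, we are done.
Assume that $\ell(a^i)=0$, and let $u$ be the coordinate in the denominator of
$\x^{a^i}$. Near $a^i$ the closure of $R$ is the half space $a(u)\geq -1$.
Hence $\ell(a)=b\cdot(a(u)+1)$ for some $b>0$. One of our three monomials does
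not involve $u$, so $b$ is an integer. Thus $\ell(p)=b\geq 1$.

Add to $S$ the vertices of a simplex in $R$ that contains $p$ in its interior.
The functions $\ell$ as above that are positive on this simplex and satisfy
$\ell(p)<1$ form a bounded subset of a lattice, hence a finite set.
By (\ref{poly}.1), each of them is $\leq 0$ at some point of $R$.
We add these finitely many points to $S$ as well.

If all points of $S$ are integrable, then (\ref{forms}.2) shows that
$\ell_E(p)\geq 1$ for every prime divisor $E$ on a resolution of $X(t,f)$.
The order of $\omega_{a^1}\otimes\omega_{a^2}\otimes\omega_{a^3}$ along $E$ is
$3\ell_E(p)-3$. So this form is regular, and $X(t,f)$ is not uniruled.
\end{say}

\begin{say}[Proof of (\ref{thm1})]\label{pf1}
For each of the 7 polytopes $R$, choose $S$ as in (\ref{poly}), and then a closed
rational polytope $Q\subset R$ that contains $S$ in its interior. We denote
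these polytopes by $Q_\xi$ and $Q_0$. Fix $e$, and then $k\geq 4$, such that
(\ref{pencil}) holds for all of them. Set $n:=ek$.

Let $V$ be the space of polynomials of degree $e\delta$ in the 11 variables.
For $t=0,1$, let $V_t$ be the space of polynomials of degree $e\delta$ in the
coordinates (\ref{exmp}.1), and let $r_t:V^k\to V_t^k$ be the restriction map.
Let
$$
U\subset \A^1\times V^k \qtq{and} U_t\subset V_t^k
$$
be the open sets where $X(t,f_1\cdots f_k)$ is klt and not uniruled.
The fiber of $U$ over $t=0,1$ is $r_t^{-1}(U_t)$.
By (\ref{pencil}) and (\ref{poly}), for each of our polytopes $Q\subset A_t$
there is a plane $P\subset V_Q^k$ such that $P\setminus 0\subset U_t$.

The map $r_1$ is surjective. The image of $r_0$ contains $V_{Q_0}^k$. Indeed,
let $(\Pi\,\x^q)^e$ be a generator of $V_{Q_0}$, with exponents $m_0,m_1,m$ at
$x_0,x_1,w$. The last inequality of $R_0$ says that $2m<2m_1+m_0$.
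So $m\leq m_1+\lfloor m_0/2\rfloor$, and every factor $w$ can be absorbed into a
factor $y_0=x_1w$ or $y_1=x_0^2w$.

Lifting $P$, we see that the complement of $r_t^{-1}(U_t)$ is a closed cone that
meets some plane only at the origin. Therefore
$$
V^k\setminus r_t^{-1}(U_t) \qtq{has codimension $\geq 2$ for} t=0,1.
\eqno{(\ref{pf1}.1)}
$$

Next we check that the moduli map $U_1\to M$ is not constant.
By (\ref{exmp}) and (\ref{forms}), the canonical class of $X(1,f)$ is Cartier
exactly at the images of the free $H$-orbits. By (\ref{exmp}.2), the set of
singular points at which it is Cartier has dimension $\leq 5$ if $f$ is square
free. It has dimension 6 if $x_0^2$ divides $f$. The latter holds at every point
of $U_1\cap V_{Q_{x_0}}^k$. On the other hand, the monomials
$x_0^3y_0^4u_0^5u_1$ and $y_1^3v_0^2v_1^4$ are relatively prime and have degree
$\delta$. So $V_1$ has no fixed component, and $f_1\cdots f_k$ is square free
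at a general point of $U_1$ by Bertini's theorem.

Thus it is enough to prove that every morphism $M_{\rm red}\to\p^N$ is constant
on the image of $U_1$.

Composing with the moduli maps gives morphisms from $U$, $U_0$ and $U_1$ to
$\p^N$. These are open subsets of affine spaces. So the morphisms are given by
$(N+1)$-tuples of polynomials without a common factor, which we call
$h$, $h_0$ and $h_1$. Each tuple is unique up to a constant, and it has no
common zero on the corresponding open set. By uniqueness, a linear automorphism
of the affine space that preserves the moduli map multiplies the tuple by a
constant. In particular, each tuple is homogeneous in $(f_1,\dots,f_k)$.

For $t=0,1$, the tuples $h(t,\cdot)$ and $h_t\circ r_t$ define the same map on
$r_t^{-1}(U_t)$, and neither has a common zero there. By (\ref{pf1}.1), neither
has a common factor. Hence
$$
h(t,\cdot)=c_t\cdot h_t\circ r_t \qtq{for some} c_t\in\C^*.
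\eqno{(\ref{pf1}.2)}
$$
So $h,h_0,h_1$ have the same degree $d$ in $(f_1,\dots,f_k)$. We need to show
that $d=0$. Assume to the contrary that $d>0$.

Write the monomials in $V_t$ as $(\Pi\,\x^a)^e$, where $a\in A_t$.
A term of $h_t$ is a product of $d$ coefficients of the $f_j$, and these belong
to points $a_1,\dots,a_d\in A_t$. Rescaling the 10 coordinates preserves the
moduli map. Thus the average
$$
\chi_t:=\tfrac1d(a_1+\cdots+a_d)\in A_t
$$
is the same for every term of every entry of $h_t$. Since $U_t$ meets $V_Q^k$,
some term does not vanish on $V_Q^k$, and so $\chi_t\in Q$. Therefore
$$
\chi_0\in R_0 \qtq{and} \chi_1\in R_\xi \mbox{ for all 6 choices of $\xi$.}
\eqno{(\ref{pf1}.3)}
$$
Interchanging $x_0$ and $x_1$, while fixing the other coordinates in
(\ref{exmp}.1), is an $H$-equivariant automorphism of $Y_0$. Hence also
$$
\chi_0(x_0)=\chi_0(x_1).
\eqno{(\ref{pf1}.4)}
$$

Now let $\Gm$ act on the 11 variables with the weights
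$$
x_0:6,\qquad x_1,y_0:0,\qquad y_1,y_2:12,\qquad u_j,v_j:j.
$$
This action preserves every $Y_t$, so $h$ is semi-invariant for it.
The coordinate $w$ has weight 0, and $\Pi$ has weight 24 on both $Y_0$
and $Y_1$. Let $\lambda(a)$ be the weight of $\x^a$. The maps $r_t$ are
equivariant, thus (\ref{pf1}.2) implies that
$$
\lambda(\chi_0)=\lambda(\chi_1).
\eqno{(\ref{pf1}.5)}
$$

We compute the two sides. Set $\Gamma(a):=\sum_j j\bigl(a(u_j)+a(v_j)\bigr)$.
Two of the equations of $A_0$ are
$$
a(w)=a(x_0)+a(x_1)+2a(y_2) \qtq{and} 3a(w)+3a(y_2)+\Gamma(a)=1.
$$
Together with (\ref{pf1}.4) they give
$6\chi_0(x_0)+9\chi_0(y_2)+\Gamma(\chi_0)=1$. Thus, by (\ref{pf1}.3),
$$
\lambda(\chi_0)=6\chi_0(x_0)+12\chi_0(y_2)+\Gamma(\chi_0)
=1+3\chi_0(y_2)>1-3\epsilon=\tfrac89.
$$
On $A_1$ we have $a(y_1)=-a(x_0)-a(x_1)$, and the exponents of the $u_j,v_j$ add
up to 0. Eliminating $y_1,u_2,v_2$, we find that on $A_1$
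$$
\lambda(a)=-6a(x_0)-12a(x_1)-2a(u_0)-2a(v_0)-a(u_1)-a(v_1).
$$
So (\ref{pf1}.3) gives $\lambda(\chi_1)<24\epsilon=\tfrac89$.
This contradicts (\ref{pf1}.5). \qed
\end{say}

\begin{say}[Proof of (\ref{thm2})]\label{pf2}
Let $\cM$ be a stack as in (\ref{moduli}) whose members have nef canonical
class, and let $M$ be its coarse moduli space. We may assume that $\cM$ is
connected. Choose $m,c$ such that (\ref{pairs}.1) holds for all members.
Then $r:=\dim|L^m|\geq 1$ and the volume of $(X,cD)$ are constant.
Let ${\rm SP}$ be the corresponding moduli space of stable pairs, and fix an
embedding ${\rm SP}\subset\p^N$.

Let $(X,L)\to S$ be a family in $\cM$. \'Etale locally on $S$, the polarization
is a line bundle and the push forward of $L^m$ is free. The universal divisor
of $|L^m|$ is then a relative Cartier divisor on $X\times\p^r\to S\times\p^r$.
By (\ref{pairs}) we obtain a morphism
$$
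\phi:S\times\p^r\to {\rm SP}\subset\p^N.
$$
After shrinking $S$, it is given by forms $\phi_0,\dots,\phi_N$ of some degree
$d$ in $r+1$ variables, with coefficients in $\cO_S$ and without common zeros.
Two divisors on $X_s$ have the same image iff they are in the same orbit of
${\rm Aut}(X_s,L_s^m)$. This group is finite by (\ref{moduli}). Hence $d>0$,
and every $Z_s:=\phi(\{s\}\times\p^r)$ has dimension $r$.

Let $B=(b_{ij})$ be an $(r+1)\times(N+1)$ matrix of indeterminates. Consider the
resultant
$$
F(B):={\rm Res}\Bigl(\sum_jb_{0j}\phi_j,\dots,\sum_jb_{rj}\phi_j\Bigr)
\in\cO_S[B].
$$
We use three standard properties of the resultant \cite[Chap.~13]{GKZ}.
It is homogeneous of degree $d^r$ in each form. A linear change of the variables
multiplies it by a power of the determinant. Over $\C$, it vanishes iff the forms
have a common zero.

By the first two properties, changing the line bundle that represents $L$, the
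basis of sections of $L^m$ or the forms $\phi_j$ only multiplies $F$ by a unit
of $\cO_S$. By the third, $F_s(B)=0$ iff the linear subspace of $\p^N$ defined
by $B$ meets $Z_s$. Thus $F_s$ is a nonzero polynomial, and it determines $Z_s$.

The degree $d$ is locally constant, hence constant on $\cM$. So the coefficients
of $F$ define a morphism from $S$ to a fixed projective space $\p^{N'}$.
This morphism does not depend on the choices and is compatible with arbitrary
base change. We get a morphism $\cM\to\p^{N'}$, and therefore a morphism
$$
\Phi:M\to\p^{N'}.
$$

Assume that $(X,L)$ and $(X',L')$ have the same image under $\Phi$.
Then they give the same subvariety of ${\rm SP}$. In particular,
$(X,cD)\cong(X',cD')$ for some $D\in|L^m|$ and $D'\in|L'^m|$, and so
$(X,L^m)\cong(X',L'^m)$. The $m$-torsion subgroup of ${\rm Pic}(X)$ is finite,
hence $\Phi$ is quasi-finite. A separated, quasi-finite morphism of algebraic
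spaces is quasi-affine \cite[II.6.15]{Knu}. Thus $M$ is a quasi-projective
scheme. \qed
\end{say}

\begin{note}\label{note}
By (\ref{forms}), the space $H^0(X,\omega_X^{[3]})$ is spanned by $y_0$ for
$X=X(1,f)$, and the same holds for every $t\neq 0$. For $X=X(0,f)$ it is spanned
by $x_0w$ and $x_1w$. So the family over $U$ in (\ref{pf1}) does not have
constant plurigenera. This cannot happen if the fibers have canonical
singularities \cite{Tak}. Thus the members that connect the two halves of
(\ref{exmp}) are necessarily not canonical, although they are klt and have
nonnegative Kodaira dimension.
\end{note}

\end{document}
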